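\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sheaf}[1]{\mathcal{#1}}
\newcommand{\OO}{\sheaf{O}}
\newcommand{\rto}{\dashrightarrow}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ch}{ch}

\title[Abelian varieties dominating Kummer type varieties]
{Abelian varieties dominating deformations of generalized Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

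\begin{document}

\begin{abstract}
We show that there is a locally complete family of polarized irreducible
symplectic fourfolds all of whose members are rationally dominated by abelian
fourfolds, although the very general member has Picard number one. More
generally, in each dimension $2n\ge4$ we find a locally complete family of
generalized Kummer type whose members are dominated by the product of an
abelian fourfold and a symplectic variety of dimension $2n-4$. In dimensions
four and six it follows that rational points are potentially dense on every
member defined over a number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective irreducible symplectic variety of dimension $2n$, with
Beauville--Bogomolov form $q$. We say that $X$ is of \emph{Kummer type} if it
is a deformation of the generalized Kummer variety $K^{n+1}A$ of an abelian
surface $A$, see \cite{beauville}.

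Gulbrandsen \cite{gulbrandsen} proved, for $A$ principally polarized of Picard
number one, that $K^{n+1}A$ has a rational Lagrangian fibration exactly when it
has a nonzero divisor class with $q=0$. The corresponding general conjecture
has now been proved by Engel and Mauri \cite{EM} and by OpenAI \cite{openai}.
Such a fibration covers $X$ with abelian varieties, and this is a main tool for
producing rational points, see for instance \cite{gong}.

A very general polarized $X$ has Picard number one, so these results do not
apply to it. The dominant map $A^n\rto K^{n+1}A$ is also lost under a general
deformation. This leaves the following problem.

\begin{question}\label{q:main}
Can a very general polarized irreducible symplectic variety be swept out by
rational images of abelian varieties of dimension at least two? Can it be
dominated by a single abelian variety of its own dimension?
\end{question}

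There are reasons to expect a negative answer. A K3 surface dominated by an
abelian surface has Picard number at least $17$. Voisin \cite{voisin-nori}
showed that a very general Calabi--Yau hypersurface is not swept out by abelian
varieties of dimension at least two. We prove that both parts of the question
nevertheless have a positive answer.

By a \emph{polarized deformation class} we mean a connected component of the
moduli space of polarized irreducible symplectic varieties $(X,h)$. For Kummer
type it has dimension four. The \emph{divisibility} of $h$ is the positive
generator of $q(h,H^2(X,\ZZ))$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $g=\gcd(3,n+1)$. There is a polarized deformation class
$\mathfrak M_n$ of varieties of Kummer type of dimension $2n$, with
\[
q(h)=\frac{(2n+2)(4n-5)}{g^2}\quad\text{and divisibility}\quad\frac{2n+2}{g},
\]
such that every member $X$ of $\mathfrak M_n$ admits a dominant, generically
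finite rational map
\[
J\times Y\rto X .
\]
Here $J$ is an abelian fourfold, and $Y$ is a point if $n=2$, a projective K3
surface if $n=3$, and a projective variety of Kummer type of dimension $2n-4$
if $n\ge4$.
\end{theorem}

Thus every member of $\mathfrak M_n$ is swept out by abelian fourfolds, and
every member of $\mathfrak M_2$ is dominated by one. By \cite{onorati},
$\mathfrak M_2$ consists of all fourfolds of Kummer type with a polarization of
square $2$ and divisibility $2$. The theorem is proved in section
\ref{sec:construction}, and the following consequence in section
\ref{sec:points}.

\begin{corollary}\label{cor:points}
Let $X$ be a member of $\mathfrak M_2$ or $\mathfrak M_3$ defined over a number
field $k$. Then $X(k')$ is Zariski dense for some finite extension $k'$ of $k$.
Both classes have such members of geometric Picard number one.
\end{corollary}

These results fall short of a statement for all polarizations. We treat one
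deformation class in each dimension, and obtain potential density only in
dimensions four and six.

Amerik and Voisin \cite{AV} gave the first examples of potential density on
irreducible symplectic varieties of Picard number one. They iterate a rational
self-map of the variety of lines $F$ of a cubic fourfold; see \cite{density}
for recent work on this dynamical approach. We know of no earlier example of
Kummer type and Picard number one, and of no earlier irreducible symplectic
variety of Picard number one dominated by an abelian variety.

The model for our construction is Voisin's map from $F\times F$ to the
symplectic eightfold of twisted cubics \cite{voisin-map}, which H.~Chen
\cite{chen} described by extensions of stable objects. We use extensions on an
abelian surface, and then deform the graph of the resulting map. The
deformation argument is that of Voisin \cite{voisin-lag} and Ran \cite{ran}.
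Abelian fourfolds were first attached to varieties of Kummer type, through
Hodge theory, by O'Grady \cite{ogrady} and Markman \cite{markman}.

\section{Preparation}

We work over $\CC$, except in section \ref{sec:points}.

\subsection{Stable objects on an abelian surface}

Let $A$ be an abelian surface. The Mukai pairing on $H^{\mathrm{ev}}(A,\ZZ)$ is
\[
\langle(r,c,s),(r',c',s')\rangle=cc'-rs'-r's .
\]
It is unimodular. We write $y^2=\langle y,y\rangle$, and
$N=\ZZ\oplus\NS(A)\oplus\ZZ$ for the algebraic part. The \emph{class} of an
object $E\in D^b(A)$ is $\ch(E)\in N$, and
$\chi(E,F)=-\langle\ch E,\ch F\rangle$.

The oriented positive definite planes in $N_\RR$ form two connected components.

\begin{theorem}[Bridgeland {\cite[sec.~15]{bridgeland}}]\label{thm:stab}
Every oriented plane $P$ in one of these components arises from a stability
condition on $D^b(A)$, in the following sense: the central charge $Z$ is the
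orthogonal projection to $P$, followed by an oriented isometry $P\cong\CC$. The
class $y$ of a stable object satisfies $y^2\ge0$.
\end{theorem}

Call the stability condition \emph{generic} for $y$ if there is no
decomposition $y=y_1+y_2$ into non-proportional classes with $y_i^2\ge0$ and
$Z(y_i)\in\RR_{>0}Z(y)$. After fixing a phase, we write $M(y)$ for the moduli
space of stable objects of class $y$.

Let $\sheaf E\in D^b(S\times A)$ be a family of such objects, and let
$x=(r,c,s)\in y^\perp\subset H^{\mathrm{ev}}(A,\ZZ)$. Let
$\theta_{\sheaf E}(x)\in H^2(S,\QQ)$ be the degree two part of
\[
p_{S*}\bigl(\ch(\sheaf E)\cdot p_A^*(r,-c,s)\bigr).
\]
It does not change when $\sheaf E$ is twisted by a line bundle on $S$. There is
a class $\theta_y(x)\in H^2(M(y),\QQ)$, defined by a quasi-universal family,
which pulls back to $\theta_{\sheaf E}(x)$ for every $\sheaf E$.

\begin{theorem}[Minamide--Yanagida--Yoshioka \cite{MYY}, Yoshioka
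\cite{yoshioka1,yoshioka2}]\label{thm:moduli}
Let $y\in N$ be primitive with $y^2=2m>0$, and let the stability condition be
generic for $y$.
\begin{enumerate}
\item $M(y)$ is a smooth connected projective symplectic variety of dimension
$2m+2$, deformation equivalent to $\widehat A\times A^{[m]}$.
\item If $m\ge3$, a fibre $K(y)$ of the Albanese map of $M(y)$ is of Kummer
type, and $\theta_y$ induces a Hodge isometry $y^\perp\cong H^2(K(y),\ZZ)$.
\end{enumerate}
\end{theorem}

By (1), the Albanese variety has dimension four. For $m=1$ the variety $M(y)$
is itself an abelian fourfold, and for $m=2$ the fibre $K(y)$ is a K3 surface.
In all cases the Albanese map becomes a trivial bundle after an isogeny. A
universal family on $M(y)$ exists if $\langle y,y'\rangle=1$ for some $y'\in N$,
see \cite[sec.~4]{BM}.

\subsection{Deformations of Lagrangian submanifolds}

The next result is essentially in \cite{voisin-lag,ran}. We give the proof
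because our ambient manifold will be a product, with many holomorphic
two-forms.

\begin{proposition}\label{prop:lag}
Let $\sheaf W\to B$ be a smooth proper family of complex manifolds over a
polydisc, with a holomorphic family of symplectic forms $\omega_b$. Let
$\Gamma\subset W_0$ be a projective Lagrangian submanifold. Suppose that for
every $b$ the class $[\omega_b]\in H^2(W_b,\CC)=H^2(W_0,\CC)$ restricts to zero
on $\Gamma$. Then $\Gamma$ extends to a smooth family of submanifolds
$\Gamma_b\subset W_b$ for $b$ near $0$.
\end{proposition}

\begin{proof}
Let $\sheaf D$ be the germ at $\Gamma$ of the relative Douady space. We show
that, over any arc in $B$ with parameter $t$, a deformation
$\Gamma_k\subset W_k$ over $R=\CC[t]/(t^{k+1})$ extends to the next order. Then
every tangent vector of $\sheaf D$ extends to a formal arc, so $\sheaf D$ is
smooth. The case $k=0$ shows that $\sheaf D\to B$ is a submersion, and the
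proposition follows.

By Deligne \cite[thm.~5.5]{deligne}, the modules
$H^j(\Gamma_k,\Omega^i_{\Gamma_k/R})$ are free, they commute with base change,
and the Hodge spectral sequence degenerates. The de Rham class of
$\omega|_{\Gamma_k}$ is zero, so $\omega|_{\Gamma_k}=0$. Hence $\omega$
identifies the normal bundle $\sheaf N_k$ with $\Omega^1_{\Gamma_k/R}$.

Choose charts with coordinates $(t,z_\alpha,y_\alpha)$ in which $\Gamma_k$ is
given by $y_\alpha=0$. On $\{y_\beta=0\}$ we have
$y_\alpha=t^{k+1}o_{\alpha\beta}+O(t^{k+2})$, and the cocycle $o_{\alpha\beta}$
represents the obstruction $o\in H^1(\Gamma,\sheaf N_0)$. The Kodaira--Spencer
class $\kappa$ of the family over the arc is represented by the differences of
the local vector fields $\partial/\partial t$. Its image in
$H^1(\Gamma_k,\sheaf N_k)$ is therefore $\pm(k+1)t^ko$.

Under $\sheaf N_k\cong\Omega^1_{\Gamma_k/R}$, this image is the restriction of
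the contraction of $\omega$ with $\kappa$. By Griffiths' formula, that
contraction is the image of $\frac{d}{dt}[\omega]\in F^1$ in $F^1/F^2$. By
hypothesis $\frac{d}{dt}[\omega]$ restricts to zero in the de Rham cohomology
of $\Gamma_k$. Degeneration gives $t^ko=0$, and freeness gives $o=0$.
\end{proof}

\section{Construction}\label{sec:construction}

Fix $n\ge2$. We will use classes $u,w\in N$ with
\begin{equation}\label{eq:gram}
u^2=2,\qquad w^2=2n-2,\qquad\langle u,w\rangle=1,
\end{equation}
and their sum $v=u+w$, which has $v^2=2n+2$. Because the pairing is one, a
general pair $(U,F)\in M(u)\times M(w)$ should have a unique non-split
extension. Moreover
\begin{equation}\label{eq:dim}
\dim M(u)+\dim M(w)=4+2n=\dim M(v).
\end{equation}
We may thus expect a dominant map $M(u)\times M(w)\rto M(v)$.

The main point is that the graph of this map is smooth. This will follow from
the fact that $M(u)$, being an abelian variety, contains no rational curve.
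After restriction to an Albanese fibre the graph is a Lagrangian submanifold,
and proposition \ref{prop:lag} lets it follow every deformation in which $u$
and $w$ remain of type $(1,1)$. The surface $A$ does not survive these
deformations, but the map does.

\subsection{Choice of the surface}

Let $A$ be an abelian surface with $\NS(A)=\ZZ H$ and $H^2=2n-2+2r(r-1)$, where
$r$ is so large that
\begin{equation}\label{eq:large}
\frac{H^2}{4n-5}>C^2,\qquad C=\sqrt{2n+2}+\sqrt{2n-2}.
\end{equation}
The classes
\[
u=(1,0,-1),\qquad w=(r,\pm H,r-1)
\]
satisfy \eqref{eq:gram}. They form a basis of a primitive, positive definite
sublattice $N_0\subset N$ of determinant $4n-5$.

The reflection in $(0,H,0)$ exchanges the two components of oriented positive
planes. So by theorem \ref{thm:stab}, for one choice of the sign there is a
stability condition with plane $N_0\otimes\RR$ such that $Z(w)/Z(u)$ lies in
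the upper half plane. We fix this choice. As $\langle u,w\rangle>0$, we may
take phases with
\[
\phi_u<\phi_v<\phi_w<\phi_u+\tfrac12 .
\]
Let $\sheaf H$ be the heart consisting of objects with phases in
$(\phi_w-1,\phi_w]$.

\begin{lemma}\label{lem:mass}
If $y\in N$ satisfies $y^2\ge0$ and $|Z(y)|\le C$, then $y\in N_0$.
\end{lemma}

\begin{proof}
Let $y_-$ be the projection of $y$ to the negative line orthogonal to $N_0$ in
$N_\RR$. If $y\notin N_0$, then $|y_-^2|\ge|\det N|/\det N_0=H^2/(4n-5)$. Hence
$y^2=|Z(y)|^2-|y_-^2|<0$ by \eqref{eq:large}.
\end{proof}

Since $Z$ is injective on $N_0\otimes\RR$, the stability condition is generic
for $u$, $w$ and $v$. Thus theorem \ref{thm:moduli} applies to all three.

\subsection{Stability of extensions}

By the \emph{stable factors} of an object we mean the Jordan--H\"older factors
of its Harder--Narasimhan factors.

\begin{lemma}\label{lem:ext}
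Let $U\in M(u)$ and $F\in M(w)$, and let
\begin{equation}\label{eq:ext}
0\to U\xrightarrow{i}E\xrightarrow{p}F\to0
\end{equation}
be an extension in $\sheaf H$ with nonzero class $\epsilon\in\Ext^1(F,U)$. Then
$E$ is stable.
\end{lemma}

\begin{proof}
The stable factors of $E$ have phases in $[\phi_u,\phi_w]$, and their central
charges add up to $Z(u)+Z(w)$. Each of these charges therefore lies in the
parallelogram spanned by $Z(u)$ and $Z(w)$. By lemma \ref{lem:mass}, each
factor has class $u$, $w$ or $v$.

If $E$ is not stable, it thus has a stable subobject $G$ of class $w$. As
$\Hom(G,U)=0$, the composition $G\to F$ is nonzero. It is then an isomorphism,
and \eqref{eq:ext} splits, a contradiction.
\end{proof}

\begin{lemma}\label{lem:hom}
For all $E\in M(v)$ and $F\in M(w)$ we have $\dim\Hom(E,F)\le1$.
\end{lemma}

\begin{proof}
The object $F$ is simple in $\sheaf H$, being stable of maximal phase. So a
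nonzero map $E\to F$ is surjective. We claim that its kernel $U$ is stable. The
stable factors of $U$ have phases in $(\phi_w-1,\phi_v]$, and their central
charges add up to $Z(v)-Z(w)$. These charges lie in the parallelogram spanned
by $Z(v)$ and $-Z(w)$, so each factor has class $v$, $-w$ or $u$ by lemma
\ref{lem:mass}. The class $-w$ is excluded by its phase. It follows that there
is just one factor, of class $u$.

Now suppose that $\Hom(E,F)$ contains a pencil. It gives a triangle
\[
\sheaf U\to\OO_{\PP^1}(-1)\boxtimes E\to\OO_{\PP^1}\boxtimes F
\]
on $\PP^1\times A$, and $\sheaf U$ defines a morphism $\PP^1\to M(u)$. For
$x\in u^\perp$, the class $\theta_{\sheaf U}(x)$ has degree
$\pm\langle x,v\rangle$. This is nonzero for some $x$, because $v$ is not
proportional to $u$. So the morphism is not constant. This is impossible, since
$M(u)$ is an abelian variety.
\end{proof}

\subsection{The graph}

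As $\langle u,w\rangle=1$, there are universal families $\sheaf U$ on $M(u)$
and $\sheaf F$ on $M(w)$. By the inequalities between the phases and Serre
duality, $\Ext^j(F,U)=0$ unless $j=1,2$. So the relative complex
$R\Hom(\sheaf F,\sheaf U)$ on $M(u)\times M(w)$ is represented by a map of
vector bundles $V_1\to V_2$, placed in degrees one and two. Their ranks differ
by $\langle u,w\rangle=1$.

Let $\PP(V_1)$ be the bundle of lines in $V_1$, and let $\Gamma\subset\PP(V_1)$
be the zero scheme of the composition $\OO(-1)\to V_1\to V_2$. Its points are
the triples $(U,F,[\epsilon])$ with $0\ne\epsilon\in\Ext^1(F,U)$. On
$\Gamma\times A$ there is a universal extension
\begin{equation}\label{eq:univ}
\sheaf U\otimes\OO(1)\to\sheaf E\to\sheaf F .
\end{equation}
By lemma \ref{lem:ext} it defines a morphism $\Gamma\to M(v)$.

\begin{proposition}\label{prop:graph}
The scheme $\Gamma$ is smooth and connected, and
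\[
\Gamma\to M(u)\times M(w)\times M(v)
\]
is a closed embedding. The projection to $M(u)\times M(w)$ is birational, and
the projection to $M(v)$ is surjective and generically finite.
\end{proposition}

\begin{proof}
Fix a point of $\Gamma$, with notation as in \eqref{eq:ext}. By lemma
\ref{lem:hom} we have $\Hom(E,F)=\CC p$.

\emph{Smoothness.} In the exact sequence
\[
\Hom(E,F)\to\Hom(U,F)\xrightarrow{f\mapsto f\epsilon}\Ext^1(F,F)
\]
the first map is zero, since $pi=0$. So the second is injective, and its Serre
dual
\[
\Ext^1(F,F)\to\Ext^2(F,U),\qquad\xi\mapsto\epsilon\xi,
\]
is surjective. Up to sign, this is the derivative of the equations of $\Gamma$
along $M(w)$, taken modulo the image of $V_1\to V_2$. That image is reached by
differentiating along the fibre of $\PP(V_1)$. Hence $\Gamma$ is smooth of the
expected dimension, which is $\dim M(u)+\dim M(w)$.

The fibre of $\Gamma$ over $(U,F)$ is a projective space of dimension
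$\dim\Hom(U,F)$. So $\Gamma$ is connected and surjects onto $M(u)\times M(w)$.
Comparing dimensions, we see that this map is birational and that
$\Hom(U,F)=0$ for a general pair.

\emph{Embedding.} The objects $E$ and $F$ determine $p$ up to a scalar, and
hence determine $U$ and $[\epsilon]$. So the map is injective. A tangent vector
killed by the projection to $M(u)\times M(w)$ is an element
$\eta\in\Ext^1(F,U)$ modulo $\CC\epsilon$, and its image in $\Ext^1(E,E)$ is
$i\eta p$. Suppose $i\eta p=0$. Then $\eta p=\epsilon p'$ for some
$p'\in\Hom(E,F)=\CC p$, so $\eta p=0$. Hence $\eta$ comes from
$\Hom(U,U)=\CC$, that is, $\eta\in\CC\epsilon$.

\emph{Generic finiteness.} Suppose $\Hom(U,F)=0$, and take a tangent vector to
$\Gamma$ with components $\xi_U,\xi_F,\xi_E$. Since $i$ and $p$ deform, we have
$i\xi_U=\xi_Ei$ and $\xi_Fp=p\xi_E$. If $\xi_E=0$, the long exact sequences
show that $\xi_U$ and $\xi_F$ come from $\Hom(U,F)$, so both vanish. Thus
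$\Gamma\to M(v)$ is unramified at a general point. It is surjective by
\eqref{eq:dim}.
\end{proof}

We now pass to Albanese fibres. Let $Y_0=K(w)$, and choose an isogeny
$A'\to\Alb M(w)$ over which $M(w)$ becomes $A'\times Y_0$. Let $\Gamma'$ be the
pullback of $\Gamma$ to the \'etale cover $M(u)\times A'\times Y_0$. The
dominant rational map
\[
M(u)\times A'\times Y_0\rto M(v)\to\Alb M(v)
\]
is a morphism, since its target is abelian. It factors through the abelian
eightfold $M(u)\times A'$, since $b_1(Y_0)=0$.

Choose a general point of $\Alb M(v)$. Let $X_0=K(v)$ be its fibre in $M(v)$,
and let $J_0$ be a connected component of its fibre in $M(u)\times A'$. Then
$J_0$ is an abelian fourfold. Let $\Gamma_0$ be the preimage of
$J_0\times Y_0$ in $\Gamma'$. By proposition \ref{prop:graph} and generic
smoothness,
\[
\Gamma_0\subset J_0\times Y_0\times X_0
\]
is a smooth connected subvariety of dimension $2n$. It is birational over
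$J_0\times Y_0$ and generically finite over $X_0$.

\subsection{Deforming the graph}

Let $\Lambda$ be the orthogonal complement of $N_0$ in
$H^{\mathrm{ev}}(A,\ZZ)$. It has rank six and signature $(2,4)$. For
$x\in\Lambda$, the triangle \eqref{eq:univ} gives
$\theta_v(x)=\theta_u(x)+\theta_w(x)$ on $\Gamma$. The twist by $\OO(1)$
contributes nothing, because $x$ is orthogonal to $u$. By restriction and the
K\"unneth formula we get morphisms of Hodge structures $\theta_J$, $\theta_Y$,
$\theta_X$ from $\Lambda_\QQ$ to the second cohomology of $J_0$, $Y_0$, $X_0$,
with
\begin{equation}\label{eq:theta}
\theta_X(x)=\theta_J(x)+\theta_Y(x)\quad\text{in }H^2(\Gamma_0,\CC),
\qquad x\in\Lambda_\CC .
\end{equation}

The lattice $N_0\cap v^\perp$ is generated by $((2n-1)u-3w)/g$. Let $h$ be its
image in $H^2(X_0,\ZZ)$. Then $q(h)=(2n+2)(4n-5)/g^2$, and $\theta_X$ is an
isometry of $\Lambda$ onto $h^\perp$. If $d$ is the divisibility of $h$, then
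\[
4n-5=|\det h^\perp|=(2n+2)\,q(h)/d^2,
\]
so $d=(2n+2)/g$.

Let $x_0\in\Lambda_\CC$ be the class of a holomorphic symplectic form on $A$.
Then $\theta_X(x_0)$ is symplectic, so its $n$-th power is nonzero on
$\Gamma_0$. By \eqref{eq:theta},
\begin{equation}\label{eq:nonzero}
\theta_J(x)^2\,\theta_Y(x)^{n-2}\ne0
\end{equation}
for $x=x_0$. Thus $\theta_J(x_0)$ and $\theta_Y(x_0)$ are classes of
holomorphic symplectic forms.

Let $B$ be a small polydisc around $[x_0]$ in the quadric
$\{x^2=0\}\subset\PP(\Lambda_\CC)$. We lift it holomorphically to
$\Lambda_\CC$, and shrink it so that \eqref{eq:nonzero} holds throughout.

\begin{lemma}\label{lem:families}
There are holomorphic deformations $J_x$, $Y_x$, $X_x$ of $J_0$, $Y_0$, $X_0$
over $B$, with holomorphic families of symplectic forms in the classes
$\theta_J(x)$, $\theta_Y(x)$, $\theta_X(x)$.
\end{lemma}

\begin{proof}
For $X_0$ this is the local Torelli theorem \cite{beauville}. In particular
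$\theta_X(x)^{n+1}=0$ for $x\in B$. The cohomology of $J_0\times Y_0$ injects
into that of $\Gamma_0$, so $(\theta_J(x)+\theta_Y(x))^{n+1}=0$. Taking
K\"unneth components and using \eqref{eq:nonzero}, we obtain
\[
\theta_J(x)^3=0,\qquad\theta_Y(x)^{n-1}=0 .
\]
If $n\ge3$, the second equation and the Fujiki relation show that
$\theta_Y(x)$ is isotropic, and the local Torelli theorem gives $Y_x$.

View $\theta_J(x)$ as a translation invariant complex two-form on the real
torus underlying $J_0$. It has rank four, since its cube is zero and its square
is not. Its kernel is a four-dimensional subspace of the complexified tangent
space, which depends holomorphically on $x$ and equals $T^{0,1}$ at $x_0$. This
subspace defines a complex torus $J_x$ on which $\theta_J(x)$ is holomorphic
and symplectic.
\end{proof}

Give $W_x=J_x\times Y_x\times X_x$ the symplectic form with class
$\theta_J(x)+\theta_Y(x)-\theta_X(x)$. By \eqref{eq:theta}, all these classes
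restrict to zero on $\Gamma_0$. In particular $\Gamma_0$ is Lagrangian in
$W_{x_0}$, and proposition \ref{prop:lag} provides submanifolds
$\Gamma_x\subset W_x$. The degrees of the two projections are topological
invariants. So $\Gamma_x$ is the graph of a dominant, generically finite
meromorphic map
\begin{equation}\label{eq:map}
J_x\times Y_x\rto X_x .
\end{equation}

The class $h$ is of type $(1,1)$ on $X_x$ and $q(h)>0$, so $X_x$ is projective
\cite{huybrechts}. Then $J_x\times Y_x$ is Moishezon and K\"ahler, hence
projective. For very general $x$ the Picard group of $X_x$ is $\ZZ h$, and $h$
is ample after a change of sign. We define $\mathfrak M_n$ to be the polarized
deformation class of one such pair $(X_x,h)$. Since $\theta_X(\Lambda)=h^\perp$,
the family over $B$ contains all small deformations of this pair. So theorem
\ref{thm:main} holds on a non-empty analytic open subset of $\mathfrak M_n$.

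\subsection{Specialization}

The members of $\mathfrak M_n$ are the fibres of a smooth projective family
over an irreducible variety $S$, an open subset of a Hilbert scheme. The data
of $J$, $Y$ and the graph of a map as in theorem \ref{thm:main} are
parametrized by countably many varieties over $S$. By \eqref{eq:map} their
images cover an analytic open set, so one of them dominates $S$.

Let $X$ be any member of $\mathfrak M_n$. We can then find a smooth pointed
curve $(T,0)$, a smooth projective family $\sheaf X\to T$ with central fibre
$X$, families $\sheaf J$ and $\sheaf Y$ of the required types over
$T\setminus\{0\}$, and a dominant, generically finite rational map
$\sheaf J\times_T\sheaf Y\rto\sheaf X$ over $T$. After a finite base change,
$\sheaf J$ and $\sheaf Y$ have semistable projective models
$\overline{\sheaf J}$ and $\overline{\sheaf Y}$. By Mumford's construction, in
the form given by K\"unnemann \cite{kunnemann}, we may assume that the central
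fibre of $\overline{\sheaf J}$ is either an abelian variety or a union of ruled
varieties.

Extend the valuation of the divisor $X\subset\sheaf X$ to the function field of
$\sheaf J\times_T\sheaf Y$. The extension is divisorial, and its divisor is
generically finite over $X$, hence not uniruled. The variety
$\overline{\sheaf J}\times_T\overline{\sheaf Y}$ has toroidal singularities, so
every exceptional divisor over it is uniruled, by Abhyankar's lemma applied to
a toroidal resolution. Our divisor is therefore a component $J\times Y'$ of the
central fibre, and we get a dominant map $J\times Y'\rto X$.

Neither factor is uniruled. So $J$ is an abelian fourfold. For $Y'$ we use a
theorem of Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}: a projective
degeneration of irreducible symplectic varieties with a non-uniruled component
is, after finite base change, bimeromorphic to a smooth family of projective
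irreducible symplectic varieties. The component $Y'$ has multiplicity one and
is not uniruled, so it is birational to the central fibre $Y$ of that family.
This completes the proof of theorem \ref{thm:main}.

\subsection{Rational points}\label{sec:points}

We prove corollary \ref{cor:points}. Let $\varphi\colon J\times Y\rto X_\CC$ be
given by theorem \ref{thm:main}.

Suppose first that $n=3$. Pullback by $\varphi$, followed by the K\"unneth
projection, is a morphism of Hodge structures from the transcendental part of
$H^2(X,\QQ)$ to $H^2(Y,\QQ)$. Its image contains $H^{2,0}(Y)$ after
complexification, since $\varphi$ is generically finite. The source has
dimension at most six, so $Y$ has Picard number at least $16$.

In both cases, $J$, $Y$ and $\varphi$ are defined over a finitely generated
$\overline\QQ$-algebra. By specializing at a general closed point, we may take
them to be defined over a number field. This does not decrease the Picard
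number of $Y$.

Rational points are potentially dense on abelian varieties, see
\cite{hassett}. A K3 surface of Picard number at least five has an elliptic
fibration, so its rational points are potentially dense by Bogomolov and
Tschinkel \cite{BT}. Hence $J\times Y$ has a Zariski dense set of points over
some number field, and so does its image $X$.

Finally, the family over $S$ is defined over $\overline\QQ$, and its geometric
generic fibre has Picard number one. By Andr\'e's specialization theorem, see
\cite[thm.~1.1]{MP}, so does the fibre over some point of $S(\overline\QQ)$.
Corollary \ref{cor:points} is proved.

\section{On the base locus}

The classical map $A^2\rto K^3A$ is birationally a quotient by a finite group.
The maps of theorem \ref{thm:main} are of a different kind, as their base locus
shows.

\begin{proposition}
Let $X$ be a member of $\mathfrak M_2$ of Picard number one, and let $\Gamma$
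be a resolution of the graph of $\varphi\colon J\rto X$. Some exceptional
divisor of $\Gamma\to J$ maps onto an ample uniruled divisor $D\subset X$, and
the extension $\CC(J)/\CC(X)$ is not Galois.
\end{proposition}

\begin{proof}
The volume forms of $J$ and $X$ pull back to proportional forms on $\Gamma$. So
the ramification divisor of $\Gamma\to X$ is supported exactly on the
exceptional divisors of $\Gamma\to J$. If all of them were contracted in $X$,
the Stein factorization of $\Gamma\to X$ would be \'etale, by purity. As $X$ is
simply connected, $\varphi$ would be birational, which is absurd. This gives
$D$. It is uniruled, and it is ample because $X$ has Picard number one.

The pullback of $D$ to $\Gamma$ is big, so it has a component which is not
exceptional over $J$. The map $\Gamma\to X$ is \'etale at the generic point of
that component. Thus both ramified and unramified divisors lie over $D$, and
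the extension is not Galois.
\end{proof}

We do not know whether a very general member of any other polarized deformation
class is dominated by an abelian variety.

\begin{thebibliography}{99}

\bibitem{AV} E.~Amerik and C.~Voisin, \emph{Potential density of rational
points on the variety of lines of a cubic fourfold}, Duke Math. J.
\textbf{145} (2008).

\bibitem{BM} A.~Bayer and E.~Macr\`i, \emph{Projectivity and birational
geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{beauville} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la
premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18}
(1983).

\bibitem{BT} F.~Bogomolov and Yu.~Tschinkel, \emph{Density of rational points
on elliptic K3 surfaces}, Asian J. Math. \textbf{4} (2000).

\bibitem{bridgeland} T.~Bridgeland, \emph{Stability conditions on K3 surfaces},
Duke Math. J. \textbf{141} (2008).

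\bibitem{chen} H.~Chen, \emph{The Voisin map via families of extensions},
Math. Z. \textbf{299} (2021).

\bibitem{deligne} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de
d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35}
(1968).

\bibitem{EM} P.~Engel and M.~Mauri, \emph{Hyperk\"ahler SYZ conjecture},
arXiv:2610.12277.

\bibitem{gong} T.~Gong, \emph{On potential density of rational points on
hyperk\"ahler varieties}, arXiv:2611.00311.

\bibitem{gulbrandsen} M.~G. Gulbrandsen, \emph{Lagrangian fibrations on
generalized Kummer varieties}, Bull. Soc. Math. France \textbf{135} (2007).

\bibitem{hassett} B.~Hassett, \emph{Potential density of rational points on
algebraic varieties}, Higher dimensional varieties and rational points,
Springer, 2003.

\bibitem{huybrechts} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds:
basic results}, Invent. Math. \textbf{135} (1999); erratum \textbf{152} (2003).

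\bibitem{KLSV} J.~Koll\'ar, R.~Laza, G.~Sacc\`a and C.~Voisin, \emph{Remarks on
degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier \textbf{68}
(2018).

\bibitem{kunnemann} K.~K\"unnemann, \emph{Projective regular models for abelian
varieties, semistable reduction, and the height pairing}, Duke Math. J.
\textbf{95} (1998).

\bibitem{markman} E.~Markman, \emph{The monodromy of generalized Kummer
varieties and algebraic cycles on their intermediate Jacobians}, J. Eur. Math.
Soc. \textbf{25} (2023).

\bibitem{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under
specialization}, Duke Math. J. \textbf{161} (2012).

\bibitem{MYY} H.~Minamide, S.~Yanagida and K.~Yoshioka, \emph{Some moduli
spaces of Bridgeland's stability conditions}, Int. Math. Res. Not. (2014).

\bibitem{ogrady} K.~G. O'Grady, \emph{Compact tori associated to hyperk\"ahler
manifolds of Kummer type}, Int. Math. Res. Not. (2021).

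\bibitem{onorati} C.~Onorati, \emph{Connected components of moduli spaces of
generalised Kummer varieties}, arXiv preprint, 2016.

\bibitem{openai} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture},
preprint, 2026.

\bibitem{density} \emph{Potential density for hyper-K\"ahler fourfolds},
arXiv:2612.42794.

\bibitem{ran} Z.~Ran, \emph{Lifting of cohomology and unobstructedness of
certain holomorphic maps}, Bull. Amer. Math. Soc. \textbf{26} (1992).

\bibitem{voisin-lag} C.~Voisin, \emph{Sur la stabilit\'e des sous-vari\'et\'es
lagrangiennes des vari\'et\'es symplectiques holomorphes}, Complex projective
geometry, Cambridge Univ. Press, 1992.

\bibitem{voisin-nori} C.~Voisin, \emph{A geometric application of Nori's
connectivity theorem}, Ann. Sc. Norm. Super. Pisa (5) \textbf{3} (2004).

\bibitem{voisin-map} C.~Voisin, \emph{Remarks and questions on coisotropic
subvarieties and $0$-cycles of hyper-K\"ahler varieties}, K3 surfaces and their
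moduli, Birkh\"auser, 2016.

\bibitem{yoshioka1} K.~Yoshioka, \emph{Moduli spaces of stable sheaves on
abelian surfaces}, Math. Ann. \textbf{321} (2001).

\bibitem{yoshioka2} K.~Yoshioka, \emph{Bridgeland's stability and the positive
cone of the moduli spaces of stable objects on an abelian surface}, Adv. Stud.
Pure Math. \textbf{69} (2016).

\end{thebibliography}

\end{document}
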